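\documentclass[runningheads]{llncs}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage{framed}
\usepackage{algorithm}
\usepackage{algpseudocode}
\newcommand{\bigo}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\PTSP}{k\mbox{-}\textrm{PTSP}}

\title{Planar Subset TSP with few inner terminals\\ in $2^{\bigo(\sqrt{k})}+n^{\bigo(1)}$ time and polynomial space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Planar Subset TSP with few inner terminals}
\institute{}

\begin{document}

\maketitle

\begin{abstract}
In Subset TSP we are given an edge-weighted undirected graph on $n$ vertices, and we look for a shortest closed walk through $k$ specified terminals. For planar graphs the best known running time is $2^{\bigo(\sqrt{k}\log k)}n^{\bigo(1)}$ [Klein and Marx, SODA 2014; Marx, Pilipczuk and Pilipczuk, FOCS 2018]. We remove the logarithm from the exponent. Our algorithm is deterministic, takes $2^{\bigo(\sqrt{k})}+n^{\bigo(1)}$ time and needs only polynomial space. Moreover, $k$ has to count only the terminals that are not on the outer face, so the result also covers TSP with few inner points in the Euclidean plane and among polygonal obstacles. The new ingredient is a polynomial-time procedure that finds a coordinate system in which the separators of the unknown optimal tour can be written down with $\bigo(\sqrt{k})$ bits.
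\end{abstract}

\section{Introduction}

The traveling salesman problem is NP-hard already for points in the plane~\cite{Pap}, but there it can be solved in subexponential time. An optimal tour does not cross itself, so it has a small separator, and trying all separators takes $n^{\bigo(\sqrt{n})}$ time~\cite{Smith,Kann,HCL}. The points on the convex hull are visited in their cyclic order, which suggests measuring an instance by the number $k$ of its inner points. For this parameter, Deineko, Hoffmann, Okamoto and Woeginger~\cite{DHOW} obtained $\bigo(2^kk^2n)$ time, and the method of Knauer and Spillner~\cite{KS} gives $k^{\bigo(\sqrt{k})}n^3$. Gawrychowski and Rusak~\cite{GR} achieved $\bigo(nk^2+k^{\bigo(\sqrt{k})})$ time in linear space.

The same dependence on the parameter appears in a far more general setting. In \emph{Subset TSP} the cities are $k$ terminals of an edge-weighted planar graph on $n$ vertices. Klein and Marx~\cite{KM} solved it in $(2^{\bigo(\sqrt{k}\log k)}+W)n^{\bigo(1)}$ time for integer lengths bounded by $W$. Marx, Pilipczuk and Pilipczuk~\cite{MPP} removed the dependence on $W$ and allowed directed edges. Both algorithms are dynamic programs with superpolynomially many states.

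In all these bounds the logarithm in the exponent has one source: a separator consists of about $\sqrt{k}$ objects, and each is chosen from polynomially many. It has been eliminated in two special cases. If every vertex is a terminal, one can use the separators of the input graph~\cite{DKW,DPBF}. For $n$ points in the Euclidean plane, de Berg, Bodlaender, Kisfaludi-Bak and Kolay~\cite{BBKK} obtained $2^{\bigo(\sqrt{n})}$ time by finding a square that an optimal tour can cross in only so many ways. Neither method applies to Subset TSP, where the graph may be much larger than $k$ and there is no notion of volume.

\paragraph{Contribution.}
We solve Subset TSP in undirected planar graphs in $2^{\bigo(\sqrt{k})}+n^{\bigo(1)}$ time and polynomial space. In addition to the $k$ terminals, the instance may have any number of terminals on the outer face (Theorem~\ref{thm:main}). Thus one algorithm, which uses no geometry of the input, improves the exponent of~\cite{KM} and of~\cite{GR} and contains the planar case of~\cite{BBKK}. We do not treat directed graphs, and our space bound is polynomial rather than linear.

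A running time of $2^{o(\sqrt{k})}n^{\bigo(1)}$ would decide Hamiltonicity of planar graphs in $2^{o(\sqrt{n})}$ time, whereas the best known algorithms for that problem differ only in the constant in the exponent~\cite{CDDV}. Such an improvement is ruled out by the Exponential Time Hypothesis. As recent preprints~\cite{OpenAI,Claude} claim to refute this hypothesis, we make no claim of optimality. Our proofs depend neither on the hypothesis nor on its refutation.

\paragraph{Overview.}
We search over separators as in~\cite{HCL,GR}, but spend only a constant number of bits on an average element of a separator. Call a pair of consecutive terminals of a tour a \emph{hop}. Section~\ref{sec:reduction} decreases the number of outer terminals to $\bigo(k^3)$ by a variant of the reduction from~\cite{GR}. Section~\ref{sec:packing} gives polynomially many linear inequalities that the hops of an optimal tour satisfy. In Section~\ref{sec:maps} we prove that every fractional solution $p$ of these inequalities is close to being planar. There is a triangulation with $\bigo(k)$ edges, each crossed by constant weight, and most of $p$ lies on hops of large weight. Reweighting then yields a short list of such pairs, one of which also fits the optimal tour. In Section~\ref{sec:searching} a separator is described as a walk through the faces of this triangulation, and a hop $e$ is named with about $\log(1/p_e)$ bits. The separator depends on the tour and may run along a hop, so a long hop is paid for only once.

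Several ideas come from earlier work. Euclidean packing properties appear in~\cite{Kann,SW,BBKK}. That local optimality makes the union of two tours sparse is the central observation of Klein and Marx~\cite{KM}. Our Lemmas~\ref{lem:dense} and~\ref{lem:linear} are a fractional counterpart, in which a subquadratic bound is improved to a linear one by separators, as in Fox and Pach~\cite{FP}. The triangulation is an analogue of a cutting~\cite{CF}, built from a Voronoi diagram in a planar graph (compare~\cite{MP}). The reweighting follows Littlestone~\cite{Lit}, the circle separators are those of Miller, Teng, Thurston and Vavasis~\cite{MTTV}, and connectivity is handled by non-crossing matchings as in~\cite{DKW,DPBF}.

\paragraph{Assumptions.}
Edge lengths are only added, subtracted and compared, so they may be integers written in binary or numbers in the Real RAM. Plane graphs are drawn on the sphere, with one face designated as outer. Logarithms are binary unless written $\ln$. All constants are absolute, and we do not optimize them.

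\section{The reduction}\label{sec:reduction}

We solve the following problem, in which the inner terminals may lie anywhere.

\begin{framed}
\noindent\emph{\textbf{Planar Traveling Salesman Problem}} $\PTSP$
\\[5pt]
\noindent Given a connected undirected plane graph $G$ on $n$ vertices with nonnegative edge lengths, $k$ \emph{inner} terminals, and any number of \emph{outer} terminals lying on the outer face, find a shortest closed walk that visits all terminals.
\end{framed}

Let $K$ be the set of all terminals and let $d$ be the distance in $G$. A \emph{hop} is an ordered pair $(a,b)$ of distinct terminals. It has tail $a$, head $b$ and length $d(a,b)$. A \emph{tour} is a cyclic ordering of $K$, viewed as a set of $|K|$ hops, and our task is to find a shortest tour. We may assume that there are at least three outer terminals. Otherwise we attach three new ones, by edges of length zero, to a terminal on the outer face, first choosing another outer face if there is no such terminal.

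An instance is \emph{tidy} if $G$ has maximum degree three, all terminals are leaves, all lengths are positive, and shortest paths are unique. Any instance can be made tidy. We move every terminal to a new leaf, placed in the outer face if the terminal is outer, and we split vertices of large degree. All new edges have length zero. Then we add $2^i\varepsilon$ to the length of the $i$-th edge, where a sufficiently small $\varepsilon>0$ is simulated symbolically. In a tidy instance we write $P_e$ for the shortest path of a hop $e$. By uniqueness, two such paths are disjoint or intersect in a common subpath.

Fix a point $\infty$ in the outer face, and join it to the outer terminals by internally disjoint curves in that face, called \emph{stems}. They order the outer terminals cyclically as $o_1,\dots,o_m$.

\begin{lemma}\label{lem:curve}
A tidy instance has an optimal tour $T$ that can be drawn as a simple closed curve $\tau$, arbitrarily close to $G$, which passes through the terminals and follows $P_e$ for each $e\in T$. This tour visits the outer terminals in the order $o_1,\dots,o_m$.
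\end{lemma}

\begin{proof}
Take a shortest closed walk and draw each traversal of an edge as a separate strand. No edge has three strands, since deleting two of them would leave a connected multigraph with even degrees, whose Euler tour is shorter. So the edge of each terminal has exactly two strands.

At every vertex, join the ends of the strands in pairs without crossings, so as to minimize the number of closed curves. If there were several curves, then by connectivity some vertex would have two cyclically consecutive ends on different curves. Joining these two ends, and also their former partners, creates no crossing and merges the two curves. Hence there is a single curve $\tau$. It passes every terminal once, and by optimality it follows shortest paths between consecutive terminals. The stems lie on one side of $\tau$, so their ends appear on the suitably oriented $\tau$ in their cyclic order.
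\qed
\end{proof}

This settles the case $k=0$. The next lemma is a cruder form of the reduction in~\cite{GR}, arranged so that its output is again an instance of our problem.

\begin{lemma}\label{lem:kernel}
For $k\ge1$, any instance can be reduced in polynomial time to a tidy instance with $k$ inner and $\bigo(k^3)$ outer terminals.
\end{lemma}

\begin{proof}
Make the instance tidy and call the pairs $(o_j,o_{j+1})$ \emph{gaps}. By Lemma~\ref{lem:curve}, an optimal tour arises by inserting at most $k$ sequences of inner terminals into distinct gaps. Inserting a sequence that starts at $u$ and ends at $v$ into the $j$-th gap costs $d(o_j,u)+d(v,o_{j+1})-d(o_j,o_{j+1})$, plus a term that does not depend on $j$. For each pair $(u,v)$, including $u=v$, mark the $k$ cheapest gaps, or all gaps if there are fewer. A sequence placed in an unmarked gap can be moved to a free gap marked for it, so some optimal tour inserts sequences only into marked gaps.

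Let $\Lambda$ be three times the total length of $G$, which exceeds the optimum. Consider a maximal run of unmarked gaps, leading from $o_a$ to $o_b$. The vertices $o_{a+1},\dots,o_{b-1}$ cease to be terminals. We draw around them, in the outer face, a new path from $o_a$ to $o_b$ with three edges of length $\Lambda$, and make its two middle vertices outer terminals. A closed walk that visits both of them either uses each of the three edges once, or pays at least $4\Lambda$ for these edges. The optimal tour above gives a walk of the first kind for all runs at once, so every optimal walk in the new instance is of this kind. Exchanging the new paths for the hops of their runs changes the length by a fixed amount, and therefore gives an optimal walk in the old instance. Finally, we make the new instance tidy.
\qed
\end{proof}

From now on we fix the reduced instance, and $T$ is its optimal tour from Lemma~\ref{lem:curve}. We assume that $k$ exceeds a suitable constant, as otherwise we can try all tours. A hop is \emph{inner} if both of its ends are inner, and it is a \emph{spoke} if exactly one is. Inner hops and spokes are the \emph{candidates}, and $\E$ is the set of all candidates. We have $|\E|=\bigo(k^4)$ and $|T\cap\E|\le 2k$.

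\section{A packing property}\label{sec:packing}

For two vertices $u,v$ of $G$, consider the candidates that would become shorter if one could move from $u$ to $v$ for free:
\[
Q_{uv}=\{(a,b)\in\E:\ d(a,u)+d(v,b)<d(a,b)\}.
\]

\begin{lemma}\label{lem:packing}
Every $Q_{uv}$ contains at most one hop of $T$.
\end{lemma}

\begin{proof}
If it contains two hops $(a,b)$ and $(a',b')$, then
\[
d(a,a')+d(b,b')\le d(a,u)+d(u,a')+d(b,v)+d(v,b')<d(a,b)+d(a',b').
\]
Reversing the part of $T$ from $b$ to $a'$ would give a shorter tour.
\qed
\end{proof}

A \emph{weighting} $p$ assigns a nonnegative weight $p_e$ to each candidate $e$, and $p(F)$ is the total weight of $F\subseteq\E$. We call $p$ \emph{admissible} if $p(Q_{uv})\le2$ for all $u,v$. Decreasing weights preserves admissibility. The \emph{load} of an edge of $G$ is the weight of the candidates whose paths use it. If $P_e$ traverses an edge from $u$ to $v$, then $e\in Q_{uv}$. So for admissible $p$ we have $p_e\le2$, all loads are at most $4$, the paths through any vertex weigh at most $12$, and $p(\E)\le4k$.

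Let $\iota(e)$ be the weight of the candidates $f$, including $e$, such that $P_f$ meets $P_e$. Put $I(p)=\sum_e p_e\iota(e)$. The trivial bound on $I(p)$ is quadratic, and we first beat it without using planarity.

\begin{lemma}\label{lem:dense}
If $p$ is admissible and $\mu=p(\E)$, then $I(p)=\bigo(\mu^{3/2})$.
\end{lemma}

\begin{proof}
For $\mu\le1$ this follows from $I(p)\le\mu^2$. Otherwise put $\theta=13+\sqrt{\mu}$, and ignore the candidates of weight zero. We show that every nonzero admissible weighting of total weight at most $\mu$ has a candidate $e$ with $\iota(e)\le25\theta$. Deleting $e$ decreases $I$ by at most $2p_e\iota(e)$, so repeating this gives $I(p)\le50\theta\mu$.

Among all subpaths of the paths $P_e$, let $S$ be a shortest one that is met by paths of total weight at least $\theta$. If there is none, we are done. The length $\rho$ of $S$ is positive, because $\theta>12$. Let $u$ be a vertex of $S$, and let $F$ be the set of candidates whose paths meet $S$. Call a vertex \emph{near} if it is within distance $6\rho$ of $u$, and \emph{far} otherwise.

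The near vertices of any $P_e$ lie on a subpath of length at most $12\rho$, so they are covered by $13$ subpaths shorter than $\rho$. By the choice of $S$, the paths that meet $P_e$ in a near vertex weigh less than $13\theta$.

Now fix a candidate $f$. We claim that the candidates in $F$ whose paths meet $P_f$ in a far vertex weigh at most $12$. Let $t$ be the tail of $f$, and put $x(z)=d(t,z)-d(t,u)$ for $z\in P_f$. Then $|x(z)|\le d(u,z)$, and $d(z,z')=|x(z)-x(z')|$ for $z,z'\in P_f$. Split the vertices of $P_f$ into three groups according to whether $x<-2\rho$, $|x|\le2\rho$ or $x>2\rho$. In each nonempty group choose a vertex $v$ that minimizes $|x(v)|$. Every far vertex $z$ of the group satisfies
\[
d(v,z)<d(u,z)-2\rho .
\]
In the first and the last group this holds because $d(v,z)=|x(z)|-|x(v)|$, and in the middle one because $d(v,z)\le4\rho$. Suppose that the path of $e=(a,b)$ visits first $y\in S$ and later such a vertex $z$. As $d(u,y)\le\rho$,
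\begin{align*}
d(a,u)+d(v,b)&\le d(a,y)+\rho+d(v,z)+d(z,b)\\
&<d(a,y)+d(u,z)-\rho+d(z,b)\le d(a,b),
\end{align*}
so $e\in Q_{uv}$. If $z$ comes before $y$, then symmetrically $e\in Q_{vu}$. Hence the candidates in question are covered by six sets of weight at most $2$, which proves the claim.

Altogether $\sum_{e\in F}p_e\iota(e)\le13\theta\,p(F)+12\mu$. Since $p(F)\ge\theta$ and $\mu\le\theta^2$, some $e\in F$ has $\iota(e)\le25\theta$.
\qed
\end{proof}

\section{Finding a map}\label{sec:maps}

A \emph{map} is a connected plane multigraph $H$ in which every face has three sides, and whose vertices include $\infty$ and all inner terminals. Apart from these points, $H$ avoids the stems and the vertices of $G$, and it meets the edges of $G$ in finitely many transversal crossings. We extend the path of each spoke along the stem to $\infty$. If $P_e$ crosses $H$ exactly $\ell(e)$ times, it is cut into $\ell(e)+1$ \emph{pieces}, each lying in one face of $H$. The \emph{weight of a face} is the sum of $p_e$ over all pieces in it.

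We will build a map from the dual graph $G^*$, in which the length of an edge is the load of the edge of $G$ that it crosses. The distance between two faces of $G$ always refers to these lengths.

\begin{lemma}\label{lem:diameter}
Let $p$ be any weighting.
\begin{enumerate}
\item For each candidate $e$, some closed walk in $G^*$ of length at most $2\iota(e)$ visits all faces of $G$ incident to $P_e$.
\item Any two faces of $G$ are at distance at most $3p(\E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Walk closely around $P_e$. A path $P_f$ that meets $P_e$ is crossed only where it branches off their common subpath, hence at most twice. This proves the first part.

For the second, take faces $y,y'$ at distance $\Delta>0$. For each $e$ let $J_e$ be the smallest interval containing the distances from $y$ to all faces incident to $P_e$. Its length is at most $\iota(e)$ by the first part, and if $P_e$ meets $P_f$, then $J_e$ meets $J_f$. Every edge of positive length on a shortest path from $y$ to $y'$ crosses some $P_e$, so the intervals cover $[0,\Delta]$. Take a subcover with the fewest intervals. Any $J_f$ meets at most three of them, since otherwise we could replace those it meets by $J_f$ and the two that reach furthest to the left and to the right. Summing $\iota(e)$ over the subcover gives $\Delta\le3\sum_fp_f$.
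\qed
\end{proof}

\begin{lemma}\label{lem:cutting}
Given an admissible $p$, we can find in polynomial time a map $H$ with $\bigo(k+I(p))$ edges, such that every face has weight $\bigo(1)$ and $\sum_ep_e\ell(e)=\bigo(k+I(p))$.
\end{lemma}

\begin{proof}
Greedily choose a maximal set $Y$ of faces of $G$ at pairwise distances at least $8$. We first bound $|Y|$, assuming $|Y|\ge2$. On the closed walk around each $P_e$, place at most $1+2\iota(e)$ marks so that every face on the walk is at distance less than $1$ from a mark. Give each of them weight $p_e$. All marks together weigh at most $4k+2I(p)$.

For $y\in Y$, let $F$ consist of the candidates whose paths are incident to a face within distance $3$ of $y$. If we set the weights outside $F$ to zero, the edges around all such faces keep their loads, so the other faces of $Y$ remain at distance more than $3$ from $y$. Hence $p(F)>1$ by Lemma~\ref{lem:diameter}, and the marks at distance less than $4$ from $y$ weigh more than $1$. These sets of marks are disjoint for different $y$, so $|Y|\le4k+2I(p)$.

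Draw $G^*$ so that $\infty$ is the vertex of the outer face. Each terminal lies inside the loop dual to its edge, and we draw $G^*$ so that each stem lies inside the loop of its terminal. Add every inner terminal to $G^*$, joining it to the vertex of its loop by an edge of length zero. All faces of the resulting graph have at most three sides, because $G$ has maximum degree three. Call $\infty$, the inner terminals and the elements of $Y$ \emph{sites}. Choose a spanning forest of shortest paths whose roots are exactly the sites. Each vertex is joined to its root by a path of length less than $8$.

Contract the forest. We get a connected plane multigraph on the sites, whose faces still have at most three sides. While some face has one or two sides, delete one of its edges. As there are at least three sites, this edge separates two different faces, so the graph stays connected and the merged face has at most three sides. In the end every face has three sides, and by Euler's formula the number of edges is linear in the number of sites.

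Now undo the contraction. Draw each remaining edge as a curve that starts at a site and follows the forest, the edge itself, and the forest again up to a site. These curves do not cross, and pulling them slightly apart gives the map $H$. Each edge of $H$ is crossed by weight at most $8+4+8$, counting repeated crossings, which bounds $\sum_ep_e\ell(e)$. Every piece has an end on a side of its face or at an inner terminal in a corner of its face. So each face has weight at most $3\cdot20+3\cdot4$.
\qed
\end{proof}

To bound $I(p)$ we divide the map into small parts.

\begin{theorem}[Frederickson~\cite{Fre}]\label{thm:division}
For every planar graph on $N$ vertices and every $r\ge1$, the vertices can be covered by sets, called \emph{districts}, such that the ends of every edge lie in a common district. Each district has $\bigo(r)$ vertices, of which $\bigo(\sqrt r)$ are \emph{shared} with other districts, and the numbers of shared vertices sum up to $\bigo(N/\sqrt r)$.
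\end{theorem}

For an admissible $p$ with positive weights and its map $H$, put $\kappa(e)=\lceil\log(4/p_e)\rceil\ge1$. The \emph{price} of a candidate is $c(e)=\ell(e)+\kappa(e)^2$ for an inner hop, and $c(e)=\ell(e)$ for a spoke.

\begin{lemma}\label{lem:linear}
The map from Lemma~\ref{lem:cutting} has $\bigo(k)$ edges, and $\sum_ep_ec(e)\le Ck$ for an absolute integer constant $C$.
\end{lemma}

\begin{proof}
Let $N=\bigo(k+I(p))$ be the number of faces of $H$. Apply Theorem~\ref{thm:division} to the dual of $H$, so that districts are sets of faces. Let the $j$-th district have $\beta_j$ shared faces. Call a candidate \emph{local} if it has no piece in a shared face. All its pieces are then in a single district. Let $\lambda_j$ be the weight of the local candidates of the $j$-th district. Then $\sum_j\lambda_j\le4k$, and $\lambda_j=\bigo(r)$ because faces have constant weight.

A candidate with a piece in the $j$-th district is local or has a piece in a shared face of this district. So such candidates weigh $\bigo(\beta_j+\lambda_j)$. Two paths that meet have pieces in a common face. Applying Lemma~\ref{lem:dense} to each district, we get
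\[
I(p)=\bigo\Big(\sum_j\beta_j^{3/2}+\sum_j\lambda_j^{3/2}\Big)=\bigo\big(Nr^{-1/4}+k\sqrt r\big).
\]
If $r$ is a large enough constant, the first term contributes at most $(k+I(p))/2$. Hence $I(p)=\bigo(k)$, so $N=\bigo(k)$ and $\sum_ep_e\ell(e)=\bigo(k)$.

Now let $r$ be arbitrary. The candidates that are not local weigh $\bigo(k/\sqrt r)$. Both ends of a local inner hop are corners of faces in one district, so there are only $\bigo(kr)$ local inner hops. Therefore the inner hops with $p_e\le r^{-2}$ weigh $\bigo(k/\sqrt r+k/r)$. In other words, the inner hops with $\kappa(e)=j$ weigh $\bigo(2^{-j/4}k)$, and $\sum_jj^22^{-j/4}$ converges.
\qed
\end{proof}

So far the prices are small on average with respect to $p$. We need them to be small on the optimal tour. Put $L=4Ck$, and call the pair $(p,H)$ \emph{good} if $\sum_{e\in T\cap\E}c(e)\le L$.

\begin{theorem}\label{thm:list}
In polynomial time we can list $\bigo(k\log k)$ pairs $(p,H)$, at least one of which is good. In every pair $p$ is positive and admissible, and $H$ is a map with $\bigo(k)$ edges and faces of weight $\bigo(1)$.
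\end{theorem}

\begin{proof}
Start with $p_e=1/|\E|$ for all $e$, and repeat the following round. If $p(Q_{uv})>2$ for some $u,v$, halve all weights in $Q_{uv}$. Otherwise compute the map $H$, output $(p,H)$, and multiply each $p_e$ by $1+\min(c(e),L)/L$.

Consider the potential $\Psi=p(\E)-\sum_{e\in T\cap\E}\ln p_e$. It is initially $\bigo(k\log k)$, and it is never negative because $x>\ln x$. A halving round changes $\Psi$ by at most $-1+\ln2$, by Lemma~\ref{lem:packing}. In any other round $p(\E)$ grows by at most $1/4$, by Lemma~\ref{lem:linear}. If the pair is not good, then $\sum_{e\in T\cap\E}\min(c(e),L)\ge L$. Since $\ln(1+x)\ge x\ln2$ for $0\le x\le1$, the potential then changes by at most $1/4-\ln2$.

So until a good pair is output, every round decreases $\Psi$ by at least $0.3$, and it is enough to run $\bigo(k\log k)$ rounds. The weights remain rational numbers with polynomially many bits.
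\qed
\end{proof}

\section{Searching over separators}\label{sec:searching}

The recursion works with the following version of the generalized problem from~\cite{HCL}. A hop \emph{enters} a set of terminals if only its head is in the set, and \emph{leaves} it if only its tail is.

\begin{framed}
\noindent\emph{\textbf{Subproblem}} $(A,\Pi)$
\\[5pt]
\noindent Given are a set $A\subseteq K\setminus\{o_1\}$ and a set $\Pi$ of pairs $(e,e')$ of hops, where $e$ enters $A$, $e'$ leaves $A$, and no hop occurs twice. A \emph{solution} is a partition of $A$ into sequences, one for each pair, starting at the head of $e$ and ending at the tail of $e'$. Its cost is the total length of the hops between consecutive terminals in the sequences and of the leaving hops $e'$.
\end{framed}

For every $A\subseteq K\setminus\{o_1\}$, the maximal runs of $T$ inside $A$ define an \emph{induced} subproblem and an induced solution. Subproblems $(A_1,\Pi_1)$ and $(A_2,\Pi_2)$ \emph{compose} to $(A,\Pi)$ if $A$ is the disjoint union of $A_1$ and $A_2$, and $\Pi_1\cup\Pi_2$ can be partitioned into chains $(e_0,e_1),(e_1,e_2),\dots,(e_{q-1},e_q)$, one for each $(e_0,e_q)\in\Pi$. This can be checked in polynomial time. Any two solutions then concatenate to a solution of $(A,\Pi)$, and their costs add up. The subproblems induced by two disjoint sets compose to the one induced by their union.

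Fix a good pair $(p,H)$. We discard the candidates with $\ell(e)>L$, as none of them is in $T$. The total number of pieces is now polynomial in $k$. Put
\[
\omega(e)=\min(\kappa(e),\log k)+\log(\ell(e)+2).
\]
Then $\omega(e)=\bigo(\log k)$, and the sum of $\omega(e)^2$ over the inner hops of $T$ is $\bigo(k)$. We will split $K\setminus\{o_1\}$ recursively so that all induced subproblems have short descriptions. The drawings used for this depend on $T$, and they appear only in the analysis.

\paragraph{A packing of disks.}
Draw $\tau$ so close to $G$ that each candidate $e\in T$ crosses $H$ exactly as $P_e$ does. Call an inner terminal \emph{anchored} if $T$ contains a spoke at it. For each anchored terminal choose one such spoke, and draw a \emph{leg} from the terminal to $\infty$. The leg runs beside the spoke, on the side of $\tau$ that contains $\infty$, and then beside the stem. The legs are disjoint except at $\infty$, and their cyclic order there is the order of the anchored terminals on $T$.

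Overlay $H$, the legs and the inner hops of $T$, turning all crossings into vertices. This is a connected plane graph, and it has $\bigo(k)$ edges because the pair is good. In it we select disjoint trees, called \emph{blobs}, and assign a weight $w$ to each.
\begin{enumerate}
\item The \emph{root} is the union of all legs. Its weight is $\log k$.
\item Each vertex $v$ of $H$ outside the root is a blob of weight $\log(\deg v+1)$. If $v$ is a terminal, we add $\omega(e)$ to this weight for both hops $e\in T$ at $v$. These hops are inner.
\item For each inner hop $e\in T$ with $\ell(e)\ge1$, the part of $e$ between its first and last crossing with $H$ is a blob of weight $\omega(e)$.
\item On each edge of the overlay that is not inside a blob we choose two interior points. Each is a blob, of weight $\omega(e)$ if it lies on a hop $e$, and of weight $1$ if it lies on $H$.
\end{enumerate}
An inner hop carries at most five blobs of the last two kinds. Hence, for some constant $c_0$, all weights are between $1$ and $c_0\log k$, and $\sum w^2\le c_0k$.

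Contracting the blobs gives a simple connected plane graph. Thicken each blob, together with the halves of the edges leaving it, to a closed topological disk, so that two disks touch only at the midpoint of an edge between them. Koebe's theorem~\cite{Koebe} states that every simple connected plane graph is the contact graph, with the same embedding, of round disks on the sphere with disjoint interiors. So after a homeomorphism of the sphere all our disks are round. We choose it so that, in each disk other than the root, the part of the inner hops of $T$ lying there is a single circular arc or is empty.

Next we represent every terminal by a point. An inner terminal that is not anchored represents itself. An anchored terminal $u$ is represented by the point where an edge from $u$ leaves the root disk. We use the edge on the inner hop of $T$ at $u$ if there is such a hop, and any edge of $H$ at $u$ otherwise. These points lie on the root circle in the order of $T$. We place the outer terminals between them, avoiding points of tangency, so that the order of $T$ is kept. Drawing the hops of $T$ that are not inner as arcs of the root circle, we obtain a simple closed curve $\tau'$ that visits the points of all terminals in the order of $T$. For a subset $R$ of the sphere, let $A(R)$ be the set of terminals whose points lie in $R$.

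\paragraph{Cutting by circles.}
The next lemma is a weighted form of the separator theorem of~\cite{MTTV}, with the same proof.

\begin{lemma}\label{lem:circle}
Suppose that each of finitely many round disks with disjoint interiors has a weight $w$ and a nonnegative mass. There is a circle that meets disks of total weight at most $c_1\sqrt{\sum w^2}$, such that the disks lying entirely on either side of it have at most $3/4$ of the total mass. Here $c_1$ is a constant, and the circle can be chosen in general position with respect to any finite set of points and circles.
\end{lemma}

\begin{proof}
We may assume that the total mass is positive. Spread each mass uniformly over its disk. By the centerpoint theorem in $\mathbb{R}^3$, there is a point such that every closed halfspace containing it has at least $1/4$ of the mass. It lies in the interior of the ball. Move it to the center by a projective transformation preserving the ball. Circles are mapped to circles, and now each side of every great circle has at most $3/4$ of the mass. A random great circle meets a disk of angular radius $\rho$ with probability at most $\rho$, and $\sum\rho^2=\bigo(1)$ by comparing areas. The expected weight met is thus at most $\sum w\rho=\bigo(\sqrt{\sum w^2})$. By Markov's inequality, a set of great circles of positive measure satisfies the bound.
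\qed
\end{proof}

Let $\eta=1/(40c_1)$ and $M_i=2c_0k\,(4/5)^i$. Let $h$ be the smallest $i$ with $\eta\sqrt{M_i}<c_0\log k$. Then $h=\bigo(\log k)$ and $M_h=\bigo(\log^2k)$. Let $R_0$ be the sphere without a tiny open disk around the point of $o_1$, so that $A(R_0)=K\setminus\{o_1\}$.

\begin{lemma}\label{lem:regions}
There is a complete binary tree of depth $h$ whose nodes are closed subsets of the sphere, called \emph{regions}. The top region is $R_0$, the children of a region are its intersections with the two sides of a circle in general position, and every region $R$ at depth $i$ satisfies
\begin{equation}\label{eq:inv}
\sum_{B\cap R\ne\emptyset}w(B)^2+\eta\sqrt{M_i}\sum_{B\cap\partial R\ne\emptyset}w(B)\le M_i,
\end{equation}
where $B$ ranges over the disks. At depth $h$, the set $A(R)$ contains at most $M_h$ inner terminals.
\end{lemma}

\begin{proof}
The boundary of $R_0$ meets only the root disk, so (\ref{eq:inv}) holds for $R_0$ when $k$ is large. Let $R$ be a region at depth $i<h$. Give each disk meeting $R$ a mass equal to its contribution to (\ref{eq:inv}), and apply Lemma~\ref{lem:circle} to these disks. Consider the left side of (\ref{eq:inv}) for a child of $R$. The disks that avoid the new circle contribute at most $\frac34M_i$. The others have total weight at most $c_1\sqrt{M_i}$, and each contributes at most $w^2+\eta\sqrt{M_i}\,w\le2\eta\sqrt{M_i}\,w$, because $i<h$. The sum is at most $(\frac34+2\eta c_1)M_i=M_{i+1}$.

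Each inner terminal in $A(R)$ can be charged to a different disk meeting $R$. This is its own disk, or, for an anchored terminal, the disk that touches the root at its point. As all weights are at least $1$, the last claim follows.
\qed
\end{proof}

\paragraph{Describing a region.}
The algorithm cannot know the disks or the circles. The next lemma shows that it does not need them.

\begin{lemma}\label{lem:code}
For every region $R$ at depth $i$, the subproblem induced by $A(R)$ has a description of at most
\[
b_i=\bigo\big((i+1)\sqrt{M_i}+(i+1)^3\log k\big)
\]
bits. Descriptions are decoded in polynomial time by a procedure that knows only the terminals, $p$, $H$, and how the candidates run through $H$.
\end{lemma}

\begin{proof}
The decoder walks through the faces of $H$. It records which edges it has crossed an odd number of times, and for each traced curve it builds a list of hops. It understands four instructions, whose arguments are written in a self-delimiting binary code.
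\begin{itemize}
\item \emph{Turn:} choose a corner of the current face and a direction, and walk around the vertex of that corner across $j$ edges. This takes $\bigo(\log(j+2))$ bits.
\item \emph{Follow:} choose a piece of a candidate $e$ in the current face, and walk along $e$, forwards or backwards, to another of its pieces.
\item \emph{Report:} choose a piece of a candidate $e$ in the current face, and append $e$ to the list.
\item \emph{Explicit:} start a new curve in any face, or append any hop to the list. This takes $\bigo(\log k)$ bits.
\end{itemize}
A piece is specified by its rank among the pieces in the face, sorted by decreasing weight. Since the face has constant weight, a piece of $e$ has rank $\bigo(1/p_e)$. Its rank is also polynomial in $k$. So following or reporting $e$ takes $\bigo(\omega(e))$ bits.

Put $s=i+1$. The region is bounded by arcs of $s$ circles in general position, so $\partial R$ consists of $\bigo(s^2)$ disjoint simple closed curves. Call such a curve \emph{small} if it lies within one disk. Every other curve consists of \emph{passages} through the disks and of parts outside the disks, and each of the latter lies in a single face of $H$. Two circles meet at most twice. Hence each disk has at most $s$ passages, and contains at most $2s$ crossings of $\partial R$ with $\tau'$. By (\ref{eq:inv}), the disks that meet $\partial R$ have total weight $\bigo(\sqrt{M_i})$.

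\smallskip\noindent\emph{Tracing the boundary.}
We trace each curve that is not small, and list in order the h ops on which it crosses $\tau'$. Every passage is replaced by a curve in the same disk with the same ends, as follows.
\begin{itemize}
\item If the blob is a point on an edge of $H$, we either cross this edge or stay in the current face.
\item If the blob lies inside an inner hop $e$, then both ends of the passage lie in faces containing pieces of $e$ that run through the disk. We follow $e$ from one to the other, and report $e$ once for each crossing.
\item If the blob is a vertex $v$ of $H$, we turn around $v$ from the corner of the entry to the corner of the exit. If $v$ is a terminal, we stop on the way in the corner containing its edge of $G$. Both hops of $T$ at $v$ have pieces there, so we can report the crossings. If necessary we add a full turn, so that the passage and its replacement together wind around $v$ an even number of times.
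\item If the blob is the root, we go along at most one leg to $\infty$, turn around $\infty$, and go along at most one leg to the exit. Going along a leg means following its spoke, possibly with a turn around its anchored terminal. This is a constant number of instructions, each of $\bigo(\log k)$ bits. The passage can cross $\tau'$ only at its ends, and we report these crossings explicitly.
\end{itemize}
In a disk $B$, each passage and each crossing costs $\bigo(w(B))$ bits, which is $\bigo(s\sqrt{M_i})$ bits in total. Starting the curves takes $\bigo(s^2\log k)$ bits. The small curves are not traced, and their $\bigo(s^3)$ crossings are listed explicitly.

\smallskip\noindent\emph{Recovering the set.}
The traced curves are closed, so the edges crossed an odd number of times form a cut of $H$. As $H$ is connected, this cut partitions the inner terminals into two classes. We compare it with the partition into $A(R)$ and its complement.

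Two points are on the same side of $\partial R$ exactly when a path between them crosses $\partial R$ an even number of times. Replacing a passage does not change these parities for points outside the interior of its disk. By our choice of turns, it does not change them for a vertex of $H$ that forms a blob either. Omitting a small curve affects the point of at most one terminal. Finally, an anchored terminal $u$ is joined to its point by a half-edge inside the root disk. The traced curves cross this half-edge only if they use the leg of $u$, which happens for at most $2s$ terminals.

So the two partitions agree except on $\bigo(s^2)$ terminals. We list these, and use one bit to select the class. The outer terminals in $A(R)$ form at most $s$ cyclic intervals, which we also list.

\smallskip\noindent\emph{Recovering the pairs.}
Let $q=\bigo(s\sqrt{M_i})$ be the number of crossings of $\partial R$ with $\tau'$, and number them in the direction of $T$. The parts of $\partial R$ between consecutive crossings form a non-crossing perfect matching of $\{1,\dots,q\}$ on each of the two sides of $\tau'$. We encode these matchings as two bracket strings of length $q$. For each boundary curve that crosses $\tau'$, we also give the number of its first listed crossing and the side to which it then departs. This takes $\bigo(q+s^2\log k)$ bits. By alternating between the two matchings, the decoder finds the number of every listed crossing. So it learns the cyclic order on $T$ of all hops crossed by $\partial R$. These include all hops of $T$ that enter or leave $A(R)$, and pairing each entering hop with the next leaving one gives the induced subproblem.
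\qed
\end{proof}

\paragraph{The algorithm.}
Algorithm~\ref{alg} simply tries all descriptions. It ignores strings that do not decode to a subproblem, and a call that finds no solution reports failure. At depth $h$ it uses brute force. It tries all choices of the two hops at each inner terminal of $A$. It then gives the hop $(o_j,o_{j+1})$ to every $o_j\in A$ that is not the tail of a chosen or leaving hop, and checks whether the result is a solution. This takes $k^{\bigo(\log^2k)}$ time and polynomial space. If the subproblem is induced by $T$, then by Lemma~\ref{lem:curve} the induced solution is among those tried.

\begin{algorithm}[t]
\caption{$\textsc{Solve}(A,\Pi,i)$, for a fixed pair $(p,H)$.}
\label{alg}
\begin{algorithmic}[1]
\If{$i=h$}
\State Fail if $A$ has more than $M_h$ inner terminals.
\State \Return the best solution found by brute force.
\EndIf
\ForAll{pairs of strings of at most $b_{i+1}$ bits each}
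\State Decode them to $(A_1,\Pi_1)$ and $(A_2,\Pi_2)$.
\If{these compose to $(A,\Pi)$}
\State Call $\textsc{Solve}(A_1,\Pi_1,i+1)$ and $\textsc{Solve}(A_2,\Pi_2,i+1)$.
\State If both succeed, concatenate the results and keep the best so far.
\EndIf
\EndFor
\State \Return the best solution kept.
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:main}
$\PTSP$ can be solved deterministically in $2^{\bigo(\sqrt{k})}+n^{\bigo(1)}$ time and polynomial space.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:kernel} and Theorem~\ref{thm:list}. For each listed pair and all $a,b\in K\setminus\{o_1\}$, run Algorithm~\ref{alg} with $A=K\setminus\{o_1\}$, $\Pi=\{((o_1,a),(b,o_1))\}$ and $i=0$. Every returned solution forms a tour together with $o_1$, and we output the shortest of these tours.

Consider a good pair and the regions from Lemma~\ref{lem:regions}. We claim that for a region $R$ at depth $i$, the call on the subproblem induced by $A(R)$ returns a solution no more expensive than the induced one. We have seen this for $i=h$. For $i<h$ it follows by induction, because by Lemma~\ref{lem:code} the loop encounters the subproblems induced by the two children of $R$. The subproblem induced by $A(R_0)$ is one of the initial ones, so the output is optimal.

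Since $\sqrt{M_i}$ decreases geometrically and $h=\bigo(\log k)$,
\[
\sum_{i=1}^hb_i=\bigo(\sqrt k+\log^5k)=\bigo(\sqrt k).
\]
A call at depth $i<h$ makes at most $2\cdot4^{b_{i+1}+1}$ recursive calls, so there are $2^{\bigo(\sqrt k)}$ calls in total. The running time is thus $2^{\bigo(\sqrt k)}n^{\bigo(1)}$, which is at most $2^{\bigo(\sqrt k)}+n^{\bigo(1)}$ because $xy\le x^2+y^2$. The recursion has depth $h$, and every call stores polynomially many bits and lengths.
\qed
\end{proof}

The geometric consequences below are stated for the Real RAM with square roots.

\begin{corollary}
The following problems can be solved deterministically in $2^{\bigo(\sqrt{k})}+n^{\bigo(1)}$ time and polynomial space, where $n$ is the size of the input:
\begin{enumerate}
\item Subset TSP with $k$ terminals in an undirected planar graph with nonnegative edge lengths,
\item Euclidean TSP in the plane with $k$ points strictly inside the convex hull,
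\item TSP with geodesic distances in a polygon with any number of holes, where all but $k$ cities lie on the outer boundary.
\end{enumerate}
\end{corollary}

\begin{proof}
In the first problem we declare all terminals inner. In the second we draw the segments between all pairs of points. In the third we draw the segments between all mutually visible pairs of cities and polygon vertices. Turning the crossings into vertices gives a plane graph of polynomial size with the same distances between the cities, and all but at most $k$ cities lie on its outer face.
\qed
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBKK}
de Berg, M., Bodlaender, H.L., Kisfaludi-Bak, S., Kolay, S.: An ETH-tight exact algorithm for Euclidean TSP. In: FOCS 2018, pp. 450--461. arXiv:1807.06933

\bibitem{CDDV}
Caroppo, S., Da Lozzo, G., Di Battista, G., Vihrovs, J.: Faster planar graph algorithms for connectivity problems via meanders. arXiv:2610.11944 (2026)

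\bibitem{CF}
Chazelle, B., Friedman, J.: A deterministic view of random sampling and its use in geometry. Combinatorica 10(3), 229--249 (1990)

\bibitem{Claude}
Claude (Anthropic): A $2^{o(n)}$ time algorithm for 3-SAT. Preprint (October 2026)

\bibitem{DHOW}
Deineko, V.G., Hoffmann, M., Okamoto, Y., Woeginger, G.J.: The traveling salesman problem with few inner points. Oper. Res. Lett. 34(1), 106--110 (2006)

\bibitem{DKW}
Deineko, V.G., Klinz, B., Woeginger, G.J.: Exact algorithms for the Hamiltonian cycle problem in planar graphs. Oper. Res. Lett. 34(3), 269--274 (2006)

\bibitem{DPBF}
Dorn, F., Penninkx, E., Bodlaender, H.L., Fomin, F.V.: Efficient exact algorithms on planar graphs: exploiting sphere cut decompositions. Algorithmica 58(3), 790--810 (2010)

\bibitem{FP}
Fox, J., Pach, J.: Separator theorems and Tur\'an-type results for planar intersection graphs. Adv. Math. 219(3), 1070--1080 (2008)

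\bibitem{Fre}
Frederickson, G.N.: Fast algorithms for shortest paths in planar graphs, with applications. SIAM J. Comput. 16(6), 1004--1022 (1987)

\bibitem{GR}
Gawrychowski, P., Rusak, D.: Euclidean TSP with few inner points in linear space. arXiv:1406.2154 (2014)

\bibitem{HCL}
Hwang, R., Chang, R., Lee, R.: The searching over separators strategy to solve some NP-hard problems in subexponential time. Algorithmica 9(4), 398--423 (1993)

\bibitem{Kann}
Kann, V.: On the Approximability of NP-complete Optimization Problems. Ph.D. thesis, Royal Institute of Technology, Stockholm (1992)

\bibitem{KM}
Klein, P.N., Marx, D.: A subexponential parameterized algorithm for Subset TSP on planar graphs. In: SODA 2014, pp. 1812--1830

\bibitem{KS}
Knauer, C., Spillner, A.: A fixed-parameter algorithm for the minimum weight triangulation problem based on small graph separators. In: WG 2006, pp. 49--57

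\bibitem{Koebe}
Koebe, P.: Kontaktprobleme der konformen Abbildung. Ber. S\"achs. Akad. Wiss. Leipzig, Math.-Phys. Kl. 88, 141--164 (1936)

\bibitem{Lit}
Littlestone, N.: Learning quickly when irrelevant attributes abound: a new linear-threshold algorithm. Machine Learning 2(4), 285--318 (1988)

\bibitem{MP}
Marx, D., Pilipczuk, M.: Optimal parameterized algorithms for planar facility location problems using Voronoi diagrams. In: ESA 2015, pp. 865--877

\bibitem{MPP}
Marx, D., Pilipczuk, M., Pilipczuk, M.: On subexponential parameterized algorithms for Steiner Tree and Directed Subset TSP on planar graphs. In: FOCS 2018, pp. 474--484

\bibitem{MTTV}
Miller, G.L., Teng, S.-H., Thurston, W., Vavasis, S.A.: Separators for sphere-packings and nearest neighbor graphs. J. ACM 44(1), 1--29 (1997)

\bibitem{OpenAI}
OpenAI: The Exponential Time Hypothesis is false. Preprint (October 2026)

\bibitem{Pap}
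Papadimitriou, C.H.: The Euclidean travelling salesman problem is NP-complete. Theor. Comput. Sci. 4(3), 237--244 (1977)

\bibitem{Smith}
Smith, W.D.: Studies in Computational Geometry Motivated by Mesh Generation. Ph.D. thesis, Princeton University (1989)

\bibitem{SW}
Smith, W.D., Wormald, N.C.: Geometric separator theorems and applications. In: FOCS 1998, pp. 232--243

\end{thebibliography}

\end{document}
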